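\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmM}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\sN}{\mathsf N}
\newcommand{\sS}{\mathsf S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}

\title{A period-doubling cascade for the Robinson tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the two-dimensional full shift on Robinson's $56$ tiles, with a
potential that charges a positive energy for every mismatch. Its ground state is
unique and non-periodic. A conjectural picture, going back to work of
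Mi\c{e}kisz, is that this state is approached through periodic phases, separated
by an infinite sequence of phase transitions at which the period grows. We prove
this picture for an explicit finite-range choice of the energies. For large
$\beta$ the pressure is non-differentiable exactly along a sequence
$\beta_n=\frac{n-2}{2}\log 2+o(1)$. Between consecutive transitions the
equilibrium state is unique and periodic, and at each transition its period
doubles.
\end{abstract}

\maketitle

\section{Introduction}

A potential $\phi$ on a symbolic system is said to have a (first-order) phase
transition at the inverse temperature $\beta$ if the pressure of $\beta\phi$ is
not differentiable in $\beta$ there. By convexity there are at most countably
many such points. It is natural to ask when there are infinitely many, and what
the phases between them look like.

For potentials of infinite range the situation is well understood. Kucherenko,
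Quas and Wolf \cite{KQW} constructed continuous potentials on a one-dimensional
full shift with phase transitions along any prescribed increasing sequence.
Kucherenko and Quas \cite{KQ}, and later Hou, Lin and Tian \cite{HLT}, went on to
prescribe the pressure function itself. Chazottes, Kucherenko and Quas \cite{CKQ}
obtained freezing transitions onto arbitrary subshifts in every dimension. Long
range is unavoidable on a one-dimensional full shift, where even H\"older
potentials have analytic pressure \cite{Ru}. In two or more dimensions van Enter
and Shlosman \cite{ES} found a nearest neighbour model with infinitely many
transitions, but its spins take values in the circle.

One motivation given in \cite{KQW} is an older question about models with a finite
alphabet and finite range. Robinson's tiles \cite{Ro} cover the plane only
non-periodically. If mismatched neighbours are allowed at an energy cost, one
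obtains a lattice gas whose ground state is a quasi-crystal \cite{Ra,M2}.
Mi\c{e}kisz \cite{M1} proved that Gibbs states of arbitrarily long period appear
in such a model as it is cooled. His theorem leaves two possibilities. Either the
period becomes infinite at some positive temperature, or there is an infinite
sequence of phase transitions. The conjectural picture recalled in \cite{KQW} is
the second one: the equilibrium states are periodic at positive temperature, the
period increases at each transition, and the quasi-crystal is reached only in the
limit. To prove it one needs an upper bound on the period, and hence control of
all equilibrium states at arbitrarily low temperature.

Several related results are known. Byington and Socolar \cite{BS} gave numerical
evidence and a scaling theory for such a cascade in a hexagonal tiling model.
Gayral, Sablik and Taati \cite{GST} used decorated Robinson tiles, with a scale
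selected by the temperature, to prescribe the zero-temperature accumulation
points of Gibbs measures. In the opposite direction, Mi\c{e}kisz and Taati
\cite{MT} constructed a finite-range model in dimension four with
quasi-crystalline Gibbs states at positive temperature. To our knowledge the
period-doubling picture has not been proved for any finite-range model.

In this paper we prove it on Robinson's own alphabet, with no additional symbols.
Put
\[
\Gamma_n=\bZ\,(2^{n+1},0)+\bZ\,(2-2^{n-1},\,2^n).
\]
We call an invariant measure \emph{periodic with lattice $\Gamma$} if it is the
average of $[\bZ^2:\Gamma]$ distinct translates of a measure that is invariant
and mixing under $\Gamma$. The following statement collects Theorem \ref{main}
and Corollaries \ref{jump} and \ref{limit}.

\begin{thmM}
Let $X$ be the two-dimensional full shift on the $56$ Robinson tiles. There is a
locally constant potential $\phi\le0$ on $X$, which vanishes exactly when the tile
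at the origin matches its east and north neighbours, and there is an increasing
sequence $\beta_n=\frac{n-2}2\log2+o(1)$, $n\ge n_0$, such that the following
hold for $\beta>\beta_{n_0}$.
\begin{itemize}
\item[(i)] The potential $\phi$ has a phase transition at $\beta$ if and only if
$\beta=\beta_n$ for some $n$.
\item[(ii)] If $\beta_{n-1}<\beta<\beta_n$, then $\beta\phi$ has a unique
equilibrium state, and it is periodic with lattice $\Gamma_n$. At $\beta_n$ there
are exactly two ergodic equilibrium states, and they are periodic with lattices
$\Gamma_n$ and $\Gamma_{n+1}$.
\item[(iii)] As $\beta\to\infty$ the equilibrium states converge to the unique
invariant measure on Robinson tilings.
\end{itemize}
\end{thmM}

The cost of a mismatch in our potential takes three values and depends on a
$9\times9$ window. We use this freedom in an essential way, and we do not decide
what happens when all mismatches have the same cost.

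The mechanism is as follows. Robinson tilings admit fault lines, which cost
nothing. We make a few kinds of mismatch cheap when they lie on a fault. They let
the hierarchy of squares stop at any level $n$, at a bounded cost per square. Some
of them can slide along the fault, which yields an entropy of order $n$ per
square. Thus the favoured level grows linearly with $\beta$. The importance of
defects on long lines of Robinson tilings was noticed, at zero temperature, by
Mi\c{e}kisz and Radin \cite{MR}.

The overall plan is that of \cite{KQW}: a sequence of subshifts $X_n$ compete,
and leaving their union is made expensive. A finite-range potential cannot confine
the equilibrium states to the $X_n$, since Gibbs measures have full support. We
prove instead a Peierls estimate at a scale depending on the temperature, and
then apply the method of Pirogov and Sinai in the form due to Zahradn\'ik
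\cite{Z}.

\section{Preliminaries}

\subsection{Thermodynamic Formalism.}
Let $\cA$ be a finite set, let $X=\cA^{\bZ^2}$, and let $T^z$, $z\in\bZ^2$, be the
shifts. Distances in $\bZ^2$ are taken in the maximum norm, and logarithms are
natural. For a locally constant $\phi:X\to\mathbb R$ we write
\[
\cE(\mu)=-\int\phi\,d\mu,\qquad
P(\beta)=\sup_\mu\big(h_\mu(T)-\beta\,\cE(\mu)\big),
\]
where $\mu$ ranges over the invariant probability measures. The measures
attaining the supremum are the \emph{equilibrium states} of $\beta\phi$. We use
the following standard facts \cite{Ru}. The equilibrium states are the invariant
Gibbs measures, and their ergodic components are again equilibrium states. A limit
of equilibrium states at $\beta_i\to\beta$ is an equilibrium state at $\beta$. The
one-sided derivatives of $P$ at $\beta$ are the extreme values of $-\cE$ on the
equilibrium states. In particular, the energy of an equilibrium state at $\beta$
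is at least that of any equilibrium state at $\beta'>\beta$.

We also need the basic estimate of the cluster expansion. Call two points of
$\bZ^2$ adjacent if they are at distance $1$. For a finite $V\subset\bZ^2$, let
$\partial V$ be the set of points of $V$ adjacent to its complement. Let $\zeta$ be
a translation invariant function on finite connected sets with
$0\le\zeta(D)\le e^{-\tau|D|/2}$, and put
\[
\Xi_\zeta(V)=\sum\prod_i\zeta(D_i).
\]
The sum is over families of disjoint, pairwise non-adjacent connected subsets of
$V\setminus\partial V$. If $\tau$ exceeds an absolute constant, then there is a
number $s(\zeta)$ such that for every finite $V$
\begin{equation}\label{cluster}
0\le s(\zeta)\le\sum_{D\ni0}\zeta(D)\le1,\qquad
\big|\log\Xi_\zeta(V)-s(\zeta)|V|\big|\le|\partial V|.
\end{equation}
See \cite{KP} or \cite[Chapters 5 and 7]{FV}.

\subsection{Robinson Tiles.}
Each side of a tile has a \emph{colour}, consisting of an arrow perpendicular to
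the side and a label. The label is $0$, $\sN$ or $\sS$ on the east and west sides,
and $0$, $\sE$ or $\sW$ on the north and south sides. The non-zero labels encode
Robinson's side arrows. There are $28$ basic tiles.
\begin{itemize}
\item Four \emph{crosses}, whose arrows all point outwards. The cross facing
north-east has label $\sN$ on its east side, label $\sE$ on its north side, and
label $0$ on the other two sides. The other crosses are its reflections.
\item Twelve \emph{horizontal arms}. The east and west sides have the same colour.
The other two arrows point inwards and have a common label. This label may be
$\sE$ only if the horizontal arrow is $\leftarrow$, and $\sW$ only if it is
$\rightarrow$.
\item Twelve \emph{vertical arms}, defined in the same way. Here the label $\sN$
requires $\downarrow$ and the label $\sS$ requires $\uparrow$.
\end{itemize}
Each tile also has a \emph{class} in $(\bZ/2\bZ)^2$. Class $(1,1)$ is available to
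crosses, $(1,0)$ to horizontal arms, $(0,1)$ to vertical arms, and $(0,0)$ to all
basic tiles. This gives the alphabet $\cA$ of $56$ tiles. Crosses of class $(1,1)$
are called \emph{small}. Two neighbouring tiles \emph{match} if their common side
has the same colour in both and their classes differ by the vector joining them.
The configurations without mismatches are the Robinson tilings. They carry a
unique invariant measure \cite{Ra,M2}.

A \emph{supertile} of order $1$ is a small cross. A supertile of order $k+1$ is a
square of side $2^{k+1}-1$, without mismatches, with a cross at its centre and
with four supertiles of order $k$, facing the centre, in its corners. It faces in
the same direction as its central cross. All arrows on the boundary of a supertile
point outwards. Their labels are $0$, except in the middle of the two sides that
it faces, where they are those of the central cross.

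A supertile lies in at most one supertile of the next order, since its orientation
fixes the position of the latter. If it lies in none, we call it \emph{maximal}.
Two supertiles that overlap share a small cross, so one contains the other.

The \emph{frame} of a supertile is the ring of sites at distance $1$ from it. The
\emph{front row} and \emph{front column} are the row and column of the frame
towards which it faces. They meet at the \emph{front corner}. Each of them contains
one \emph{tip}, the site that receives a non-zero label from the supertile.

\section{Proof of the Main Theorem}

The potential $\phi$ is defined below and depends on a parameter $J$.

\begin{theorem}\label{main}
If $J$ is large enough, there is an increasing sequence
$\beta_n=\frac{n-2}2\log2+o(1)$, $n\ge n_0$, with the following property. For
$n>n_0$ and $\beta\in[\beta_{n-1},\beta_n]$, the potential $\beta\phi$ has an
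ergodic equilibrium state $\mu_{n,\beta}$ that is periodic with lattice
$\Gamma_n$, and
\[
\cE(\mu_{n,\beta})=(3+o(1))\,4^{-n}
\]
uniformly in $\beta$. For $\beta>\beta_{n_0}$ there are no other ergodic
equilibrium states.
\end{theorem}

We first define $\phi$ and describe the configurations that contain only cheap
mismatches (Lemmas \ref{corner}--\ref{rigid}). We then estimate the weight of all
other configurations (Lemma \ref{peierls}) and identify the equilibrium states
(Lemma \ref{phases}).

Fix a small cross $t_*$. A site $z$ is a \emph{hole} if it carries $t_*$, the eight
tiles around it match one another, and the tiles at $z+(1,1)$ and $z+(1,-1)$ are
small crosses, one facing east and the other west. The four edges at a hole are
mismatched, because the classes are wrong. The four \emph{colours of the hole} are
those presented to it by its neighbours. A north or south side is called
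\emph{plain} if its arrow points inwards and has label $0$. Put
$c_0=(\rightarrow,0)$, $c_1=(\rightarrow,\sN)$ and $c_2=(\rightarrow,\sS)$.

A \emph{mark} or an \emph{emitter} is a single hole, and a \emph{link} is a pair of
holes at $z$ and $z+(2,0)$, with the following colours.
\[
\begin{array}{l|cccc}
&\text{west}&\text{east}&\text{south}&\text{north}\\ \hline
\text{mark}&c_1&c_0&\text{plain}&\text{plain}\\
\text{emitter}&c_0&c_1&(\downarrow,\sW)&\text{plain}\\
\sE\text{-link, first hole}&c_0&c_2&(\uparrow,\sE)&\text{plain}\\
\sE\text{-link, second hole}&c_2&c_1&\text{plain}&(\downarrow,\sW)\\
\sW\text{-link, first hole}&c_0&c_2&(\uparrow,\sW)&\text{plain}\\
\sW\text{-link, second hole}&c_2&c_1&\text{plain}&(\uparrow,0)
\end{array}
\]
Emitters and links are called \emph{junctions}. The holes belonging to marks and
junctions are called \emph{stars}. An \emph{error} is a mismatched edge that is not
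incident to a star.

An error costs $J$, an edge at a mark or an emitter costs $1/4$, an edge at a link
costs $1/8$, and a matched edge costs nothing. We let $-\phi(x)$ be the total cost
of the two edges from the origin to $(1,0)$ and $(0,1)$. Then $\phi$ depends only on
the sites within distance $4$ of the origin. Each mark and each junction has energy
$1$.

From now on we treat a star as a tile of class $(0,0)$ with the colours in the
table, and not as a cross. With this convention everything matches in a square
without errors. In such a square we take coordinates in which the small crosses
occupy the sites with both coordinates odd.

The arm between two consecutive small crosses of a row has equal labels on its two
sides. So these crosses alternately face east and west, and two that face each
other have the same vertical direction. The analogous statement holds in columns.
Call an even row a \emph{wall} if the small crosses directly above and below it
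have opposite horizontal directions. By alternation, this holds all along the row
if it holds at one place. Stars occur only on walls. The rows between consecutive
walls form a \emph{band}. We record three properties of walls.
\begin{itemize}
\item[(W1)] No small cross faces a wall, and no wall passes through a supertile.
\item[(W2)] There is no cross on a wall.
\item[(W3)] There is no vertical arm on a wall to the west of a star.
\end{itemize}
Property (W1) holds because small crosses that face each other vertically, or that
lie in one column of a supertile, have the same horizontal direction. For (W2),
take an even site of a wall. Either above or below it, the two diagonally adjacent
small crosses face each other. They face away from the wall, so the arm between
them sends its arrow into the site. For (W3), note that by (W2) an arrow
$\rightarrow$ on a wall leaves a horizontal arm or a star. Hence all arrows to the
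west of it are $\rightarrow$ as well.

\begin{lemma}\label{corner}
Let $S$ be a supertile in the interior of a square without errors. The front corner
of $S$ sends an arrow along the front column to the tip. If the front row is not a
wall, then the front corner is a cross. If the front row is a wall and $S$ faces
east, then $S$ faces north-east and its upper tip is the first star of an
$\sE$-link.
\end{lemma}

\begin{proof}
The sites of the frame other than its corners receive arrows from $S$, so they are
not crosses. Consider a tip that is not a star. If it absorbs the labelled arrow
from $S$, then the label forces its own arrow to point away from the front corner.
If it lets the labelled arrow through, then its other two arrows point inwards. In
both cases an arrow enters the tip from the direction of the front corner. Tracing
this arrow back, we find that it leaves the front corner.

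By (W1) this applies to the tip in the front column. If the front row is not a
wall, it applies to both tips, and the front corner has two outgoing arrows, so it
is a cross. Now suppose that the front row is a wall and that $S$ faces east. If
the tip on the wall were not a star, the front corner would send out a vertical
arrow and an arrow $\leftarrow$. It would be a cross, contrary to (W2). So this tip
is a star receiving the label $\sE$, and the table has only one such entry.
\end{proof}

A \emph{pair} consists of two supertiles of the same order, facing north-east and
north-west, with a common front column and with a wall as their front row. We also
require that their upper tips begin an $\sE$-link and a $\sW$-link respectively,
and that the common column carries $(\downarrow,\sW)$ from an emitter. The first
step of the next proof is Robinson's argument \cite{Ro}.

\begin{lemma}\label{trapped}
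Let $S$ be a maximal supertile of order $k$ with no error within distance
$100\cdot2^k$. Then $k\ge3$, $S$ belongs to a pair, and both rows of its frame are
walls.
\end{lemma}

\begin{proof}
We use induction on $k$. Put $\ell=2^k$. We only consider sites within distance
$20\ell$ of $S$. There every small cross in the band of $S$ lies in a supertile of
order $k$. Indeed, otherwise it would lie in a maximal supertile of order $j<k$,
and the band would have just $2^j-1$ rows. Let $S'$ be a supertile of order $k$ in
this band.

\emph{Step 1. If the front row of $S'$ is not a wall, then $S'$ is not maximal.}
The front corner $z$ is a cross, and its four diagonal neighbours lie in supertiles
of order $k$. None of these contains $z$, since it would overlap $S'$. None
contains a horizontal or vertical neighbour of $z$, since no arrow enters a
supertile. So each of the four has $z$ as a corner of its frame. The sites between
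two of them receive arrows from both sides and are not stars. They are therefore
arms, and the labels on their two sides agree. Since $S'$ faces $z$, so do the
other three, and together they form a supertile of order $k+1$.

\emph{Step 2. If the front row of $S'$ is a wall, then $k\ge3$ and $S'$ belongs to
a pair.} By (W1) we have $k\ge2$. The supertile of order $k$ next to the wall on
the other side of the front column is aligned with $S'$. Comparing labels, we see
that it has the same front row and column as $S'$. One of the two faces east. By
Lemma \ref{corner} both face north, there is an $\sE$-link at the left tip, and the
common column points down. For $k=2$ the top of this column would be the second
star of the link, whose south side is plain. Hence $k\ge3$.

The inductive hypothesis for orders $1$ and $2$ now gives a further property.
\begin{itemize}
\item[(W4)] A site of a wall with a non-zero label on its north or south side is a
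star.
\end{itemize}
At odd sites this follows from (W1). At an even site, the two small crosses in the
proof of (W2) lie in a supertile of order $2$. It is not maximal, so it does not
face the wall. Thus one of the two sides has label $0$, and on an arm the two
labels are equal.

By (W4) the right tip begins a $\sW$-link. By (W3) the top of the common column is
not a vertical arm, so it is an emitter.

\emph{Step 3. The row beneath the pair containing $S$ is a wall.} Let the pair
occupy $(0,2\ell)\times(0,\ell)$, and suppose that row $0$ is not a wall. Call the
supertiles of order $k+1$ \emph{large}. A small cross in row $-1$ beneath a pair
lies in a supertile of order $k$ with top row $-1$. By Step 2 this supertile does
not face a wall. By Step 1 it lies in a large supertile, which again has top row
$-1$. Let $B$ be the large supertile containing $(\ell+1,-1)$.

Suppose first that $B$ contains $(\ell,-1)$. Then $B$ must match the label $\sW$
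arriving at $(\ell,0)$. So $B=(0,2\ell)\times(-2\ell,0)$ faces north-west, and
$(0,0)$ is a cross by Lemma \ref{corner}. The supertile of order $k$ containing
$(-1,1)$ is then $(-\ell,0)\times(0,\ell)$. A large supertile containing it could
not cross the wall, so it would be entered by the westward arrow of this cross.
Hence it is maximal, and there is a second pair in $(-2\ell,0)\times(0,\ell)$.
Beneath this pair lies the large supertile $(-2\ell,0)\times(-2\ell,0)$. The sites
$(i,0)$ with $-2\ell<i<0$ are therefore horizontal arms, and they carry the arrow
$\leftarrow$ of the cross. But $(-\ell,0)$ receives the label $\sW$, which requires
$\rightarrow$. This is a contradiction.

In the remaining case $B=(\ell,3\ell)\times(-2\ell,0)$. There is no room for a
large supertile between $B$ and the wall, so there is a second pair in
$(2\ell,4\ell)\times(0,\ell)$. The sites $(\ell,0)$ and $(3\ell,0)$ receive
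$(\downarrow,\sW)$, so they are not crosses, and $B$ faces south by Lemma
\ref{corner}. An arm receiving $(\downarrow,\sW)$ has the arrow $\rightarrow$ on its
west side. Tracing this arrow back from $(3\ell,0)$, we find that $(2\ell,0)$ is a
horizontal arm. Its label is $0$, as $B$ faces south. So the column between the two
pairs carries $(\downarrow,0)$, and this arrow leaves the site $(2\ell,\ell)$ of the
wall. No star sends out this colour, and (W2) and (W3) exclude the other tiles. This
is again a contradiction.
\end{proof}

We can now define the competing subshifts. Let $k\ge4$ and $\ell=2^k$. Place a pair
of order $k$ in $(0,2\ell)\times(0,\ell)$, with its $\sE$-link beginning at
$(\ell/2,\ell)$, its emitter at $(\ell,\ell)$ and its $\sW$-link beginning at
$(3\ell/2,\ell)$. Let the column to the left of the pair carry $(\uparrow,0)$.
Repeat this pattern along $\Gamma_k$. The rows between the pairs are walls, because
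$2-\ell/2\equiv2\pmod4$. The columns above each wall end exactly at the second stars
of its links, with the correct colours. Between any two consecutive junctions put
one mark, at an arbitrary even site, and fill the rest of the walls with horizontal
arms. Let $X_k$ be the set of all translates of the resulting configurations. They
have no errors.

A fundamental domain of $\Gamma_k$ has area $A_k=2^{2k+1}$. It carries three
junctions and three marks, so its energy is $6$. The marks can be placed in
\[
N_k=(\ell/4-2)(\ell/4-1)(\ell/2-2)\sim2^{3k-5}
\]
ways. The pressure of $\beta\phi$ on $X_k$ is thus
\[
p_k=\frac{\log N_k-6\beta}{A_k}.
\]

\begin{lemma}\label{rigid}
There is an absolute constant $C_1$ with the following property. If $S$ is a
maximal supertile of order $k$ with no error within distance $C_12^k$, then $k\ge4$,
and the configuration agrees with an element of $X_k$ within distance $10\cdot2^k$
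of $S$.
\end{lemma}

\begin{proof}
We shall apply Lemma \ref{trapped} only to supertiles of order at most $k+O(1)$
within distance $O(2^k)$ of $S$, and this determines $C_1$. Put $\ell=2^k$. The
band of $S$ has $\ell-1$ rows, so it is filled with pairs of order $k$. Call such a
band a \emph{strip} of order $k$.

The upper wall of a strip contains links at intervals $\ell$. By (W4), the middle
column of each pair ends at an $\sE$-link on the lower wall. By (W3), neither wall
contains a vertical arm. It follows that every column between two supertiles of the
strip begins at a star. It carries $(\downarrow,\sW)$ or $(\uparrow,0)$, and in both
cases its lower end is the second star of a link.

By Lemma \ref{trapped}, a supertile resting on a wall does not face south, so the
north sides of the wall beneath it are plain. Hence no supertile of order $k+1$
rests on the upper wall, and the band above is a strip of order at most $k$. The
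lower wall receives the label $\sE$ from below at intervals $2\ell$, whereas a
supertile has at most one non-zero label on its north side. Hence no supertile of
order $k+3$ touches this wall from below, and the band below is a strip of order at
most $k+2$.

Now consider two adjacent strips. The second stars of the links between them are
exactly the lower ends of the columns separating the supertiles of the upper strip.
The first stars are exactly the upper tips in the lower strip. So the two strips
have the same order. The middle columns of the upper pairs end at the $\sE$-links.
The remaining columns therefore meet the $\sW$-links, and they point up. Thus the
strips and the junctions are placed as in $X_k$. Each junction changes $c_0$ to
$c_1$, so there is exactly one mark between consecutive junctions. For $k=3$ there is
no room for the mark between the $\sE$-link and the emitter. Repeating the argument
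for a bounded number of strips completes the proof.
\end{proof}

For the next two lemmas we fix a large $n$ and take
\[
\beta\in I_n=\big[\tfrac16\log N_{n-1},\ \tfrac16\log N_n\big],
\qquad p=\max(p_n,p_{n+1}).
\]
We have $8\le N_{k+1}/N_k\le9$ for large $k$. Hence $p_k\le0$ for $k<n$, and
$p_{n+1+j}\le(1+2j)4^{-j}p_{n+1}$ for $j\ge1$. Consequently
\begin{equation}\label{scales}
e^{2\beta}\asymp2^n,\qquad p\asymp4^{-n},\qquad
p_k\le\tfrac34p\quad\text{for }k\ne n,n+1.
\end{equation}

It is convenient to sum out the sliding marks. A \emph{slot} is the set of sites
strictly between two junctions that lie on one row at distance at most $2^{n+1}$,
provided that two conditions hold. First, it consists of one mark and of horizontal
arms whose north and south sides are plain. Second, the rectangle formed by it and
its vertical neighbours has no mismatch except at the mark. The \emph{size} of a
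slot is its number of even sites. Moving the mark to another of these sites, and
recolouring the arms, does not affect the errors, the junctions, the slots or the
energy. A configuration is \emph{reduced} if the mark of each slot is as far west
as possible. We write $\hat x$ for the reduction of $x$.

Let $L=4^{n+1}$, so that $L\bZ^2\subset\Gamma_n\cap\Gamma_{n+1}$. Divide the plane
into $L\times L$ \emph{blocks}, and identify the set of blocks with $\bZ^2$. For a
block $b$ put
\[
w_b(x)=\exp\Big(\beta\sum_{z\in b}\phi(T^zx)\Big)
\prod_{\text{slots beginning in }b}(\text{size of the slot})
\]
if these slots are reduced, and $w_b(x)=0$ otherwise. This depends only on $b$ and
the adjacent blocks. Suppose that $x$ is distributed according to a Gibbs measure
for $\beta\phi$. Then, given $\hat x$, the marks are independent and uniform in their
slots. Moreover, the law of $\hat x$ on finitely many blocks, given the rest of
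$\hat x$, is proportional to $\prod_bw_b$.

The reduced elements of $X_n\cup X_{n+1}$ are written $x^q$. They are indexed by the
\emph{types} $q=(k,v)$, where $k\in\{n,n+1\}$ and $v\in\bZ^2/\Gamma_k$. We have
$\log w_b(x^q)=g_q$, where $g_q=p_kL^2$, and we put $g=pL^2=\max_qg_q$. In a reduced
configuration, a block is \emph{$q$-good} if the configuration equals $x^q$ on it
and on the eight adjacent blocks. It is \emph{bad} if it is not $q$-good for any
$q$. Adjacent good blocks have the same type.

A \emph{contour} $\gamma$ is a finite connected component $D$ of the set of bad
blocks, called its support, together with the configuration on it. Let $Y$ be a
component of the complement of $D$. By planarity, the blocks of $Y$ adjacent to $D$
form a connected set, so they have a common type $r(Y)$. Filling each $Y$ with
$x^{r(Y)}$ gives a configuration $x^\gamma$ whose only contour is $\gamma$. We set
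$\rho(\gamma)=\prod_{b\in D}w_b(x^\gamma)$.

\begin{lemma}\label{peierls}
If $J$ and $n$ are large enough, then for every finite connected set $D$ of blocks
\[
\sum_{\gamma\text{ with support }D}\rho(\gamma)\le e^{(g-\tau)|D|},
\qquad\text{where }\tau=8n.
\]
\end{lemma}

\begin{proof}
All implied constants in this proof are absolute. We consider the contours with
exactly $m$ errors, and wrap each $x^\gamma$ around a large torus whose side is a
multiple of $L$.

Call a maximal supertile of order $k$ \emph{exposed} if there is an error within
distance $(C_1+5)2^k$. There are $O(m)$ exposed supertiles of each order. Supertiles
of order greater than $n+1$ lie in $D$, so those with $2^k>L$ number $O(|D|)$
altogether. Hence there are $O(nm+|D|)$ exposed supertiles.

A maximal supertile of order $k$ that faces north-east and has no error within
distance $C_12^k$ determines a \emph{cell}. In the coordinates used to define $X_k$,
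this is the rectangle $(0,2\ell]\times(0,\ell]$. We attach to the cell its three
junctions and the three marks that follow them to the east. By Lemma \ref{rigid},
cells are disjoint. A cell is \emph{outer} if its $\sE$-link begins in a good block,
and \emph{inner} otherwise.

By periodicity, each good block $b$ accounts for outer cells of total area $L^2$ and
total weight $w_b$, the weight of a cell being $N_ke^{-6\beta}$. So the area not
covered by outer cells is exactly $|D|L^2$. Also $\rho(\gamma)$ equals $e^{-\beta H}$
times the product of the sizes of the slots not attached to outer cells, where $H$
is the energy not attached to outer cells. We let the marks of these slots slide
again. The sum to be estimated becomes $\sum_xe^{-\beta H(x)}$, taken over a family
of distinct configurations.

We sort these configurations by their \emph{outline}, which records:
\begin{itemize}
\item[(a)] the types $r(Y)$, the errors, and the tiles within distance $10$ of the
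errors;
\item[(b)] the positions and orientations of the maximal supertiles;
\item[(c)] the tiles at the corners, and at the midpoints of the sides, of the frames
of exposed supertiles.
\end{itemize}
The outline and the positions of the marks determine $x$. Indeed, (b) gives the tiles
in supertiles, and Lemma \ref{rigid} gives those on the frames of unexposed maximal
supertiles. Any other site not recorded in (a) or (c) lies between two supertiles
and receives the label $0$ from both. It is an arm running along their frames, or a
mark. Along a run of such sites the colour changes only at marks, and the run ends at
a site that is already known.

\emph{Step 1. The number of outlines is $\exp O(n(m+|D|))$.} There are at most $8|D|$
components $Y$, and $O(4^n)$ types. The errors can be placed in at most
$L^{2m}e^{O(|D|)}$ ways. This deals with (a), and our bound on the number of exposed
supertiles deals with (c).

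For (b), let $\cS_j$ be the set of positions of all supertiles of order $j$. The data
in (a) determine the class of every site, and hence $\cS_1$. Suppose that we know
$\cS_j$ and know which of its members are maximal. The members of $\cS_{j+1}$ that
meet a good block are known from the types. The remaining non-maximal members of
$\cS_j$ form a bounded set that is partitioned into $2\times2$ arrays. Such a
partition is unique, because the leftmost member of the lowest row must be the lower
left member of its array, and we can continue inductively. So $\cS_{j+1}$ is
determined.

It remains to specify, for each $j$, the maximal members of $\cS_j$ and their
orientations. All the orders with $2^j>L$ together require $O(|D|)$ bits. For each of
the $O(n)$ other orders, divide the torus into squares of side $2^j$. Only $O(m)$ of
them lie within distance $(C_1+5)2^j$ of an error, and we record the supertiles
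meeting these squares individually. The other squares form $O(m+1)$ connected
clusters. By Lemma \ref{rigid}, if one supertile of order $j$ meeting a cluster is
maximal then all of them are, and the orientation of one determines the others. Thus
$O(m+1)$ bits suffice for each order.

\emph{Step 2. The sum over the marks.} Fix an outline. Summing over the marks of an
inner cell of order $k$ gives the factor $N_ke^{-6\beta}=e^{p_kA_k}$.

Call a mark \emph{stray} if it is not attached to a cell. Follow the colour $c_1$
westwards from a stray mark. By (W2) we reach a junction, unless we first come within
distance $10$ of an error. The latter happens for only $O(m)$ marks. Distinct marks
lead to distinct junctions, and these junctions are not attached to cells. So $t$
stray marks account for an energy of at least $2t-O(m)$.

Every mark lies on the top row of the frame of a maximal supertile, namely the one
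containing its south-west neighbour. For a stray mark this supertile is exposed, by
Lemma \ref{rigid}. By \eqref{scales}, the sum of $e^{-2\beta t}$ over all ways of
placing $t\ge0$ marks on this row, for a supertile $S$ of order $k$, is
\[
(1+e^{-2\beta})^{2^k+1}=\exp O(2^{k-n}).
\]
This is $O(1)$ if $k\le n+1$. It is $O(e^{p|S|/8})$ if $k>n+1$, because
$p|S|\asymp4^{k-n}$.

Let $\Delta$ be the area covered neither by outer cells nor by inner cells of order
$n$ or $n+1$. The latter cells contribute at most $p(|D|L^2-\Delta)$ to the exponent.
The other inner cells contribute at most $\frac34p\Delta$, by \eqref{scales}. The
terms $p|S|/8$ add up to at most $\frac18p\Delta$. Since $\beta\asymp n$, the total
weight of the outline is at most
\begin{equation}\label{outline}
\exp\big(g|D|-\tfrac18p\Delta-\beta Jm+O(n(m+|D|))\big).
\end{equation}

\emph{Step 3. Conclusion.} Suppose that a block with no error within distance $4L$
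meets a cell of order $n$ or $n+1$. Repeated use of Lemma \ref{rigid} shows that this
block is good. Therefore
\[
|D|\le O(m)+\Delta/L^2.
\]
We have $pL^2\asymp4^n$ and $\beta\asymp n$. So for $J$ and $n$ large, the product of
\eqref{outline} with the number of outlines is at most $e^{(g-8n)|D|-m-1}$. Summing
over $m\ge0$ finishes the proof.
\end{proof}

We now fix $J$ as in Lemma \ref{peierls}. The next proof follows Zahradn\'ik
\cite{Z}; see also \cite[Chapter 7]{FV}. We give the argument because the number of
types grows with $n$, and we need constants that do not depend on it.

\begin{lemma}\label{phases}
Let $n$ be large and $\beta\in I_n$. There is a set of types, called stable, and a
measure $\mu_q$ for each stable $q$, such that the following hold.
\begin{enumerate}
\item If $(k,v)$ is stable, then $p_k\ge p-L^{-2}$.
\item The measure $\mu_q$ is invariant and mixing under $L\bZ^2$. A given block is
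$q$-good in $\hat x$ with $\mu_q$-probability at least $1-e^{-2n}$.
\item Every equilibrium state of $\beta\phi$ is a convex combination of the $\mu_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be a finite set of blocks with connected complement. Let $Z_q(V)$ be the sum
of $\prod_{b\in V}w_b$ over the configurations that equal $x^q$ outside $V$ and in
which all blocks of $\partial V$ are $q$-good. Let $\nu_{q,V}$ be the corresponding
probability measure. For a finite connected $D$, let $Y$ range over the finite
components of its complement, and let $\Int D$ be their union. Note that
$\sum_Y|\partial Y|\le8|D|$. Put
\[
K_q(D)=\sum_\gamma\rho(\gamma)\,e^{-g_q|D|}\prod_Y\frac{Z_{r(Y)}(Y)}{Z_q(Y)},
\]
where $\gamma$ ranges over the contours with support $D$ and exterior type $q$.
Decomposing according to the outermost contours, and iterating, gives
$Z_q(V)=e^{g_q|V|}\,\Xi_{K_q}(V)$. Define
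\[
\zeta_q(D)=\min\big(K_q(D),e^{-\tau|D|/2}\big),\quad f_q=g_q+s(\zeta_q),\quad
f=\max_qf_q,\quad a_q=f-f_q.
\]
Call $q$ stable if $a_q=0$. By \eqref{cluster} we have $g\le f$ and
$g-g_q\le a_q+1$, which proves (1). Also
\begin{equation}\label{lower}
Z_q(V)\ge e^{f_q|V|-|\partial V|}.
\end{equation}

\emph{Step 1. An upper bound.} Call a block \emph{unsettled} if it is not $q$-good
for any stable $q$. Let $u_V$ be the number of blocks joined to $\partial V$ by a path
of unsettled blocks of $V$. Choose $\epsilon\in(0,1]$ with $\epsilon\le a_q/2$ for all
unstable $q$. Define $\tilde Z_q(V)$ in the same way as $Z_q(V)$, with an extra factor
$e^{\epsilon u_V}$. We prove by induction on $|V|$ that
\begin{equation}\label{upper}
Z_q(V)\le\tilde Z_q(V)\le e^{f|V|+2|\partial V|}.
\end{equation}

Let $\diam D$ be the side of the smallest square containing $D$. Call $D$
\emph{short} if $a_q\diam D\le1$, and \emph{long} otherwise. For short $D$ we have
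$a_q(|D|+|\Int D|)\le|D|$. So for short $D\subset V\setminus\partial V$, Lemma
\ref{peierls}, \eqref{lower} and the inductive hypothesis give
\[
K_q(D)\le e^{(a_q+1-\tau)|D|}\prod_Ye^{a_q|Y|+3|\partial Y|}
\le e^{(26-\tau)|D|}\le e^{-\tau|D|/2}.
\]
Thus $K_q(D)=\zeta_q(D)$. If $q$ is stable, then every $D$ is short and $u_V=0$, so
\eqref{upper} follows from \eqref{cluster}.

Suppose that $a_q>0$. Fix the supports $D_i$ of the long outermost contours, and put
$G=V\setminus\bigcup_i(D_i\cup\Int D_i)$. Only short contours occur in $G$, so the sum
over the configurations in $G$ is at most $e^{f_q|G|+|\partial G|}$. We have
$|\partial G|\le|\partial V|+8\sum_i|D_i|$ and
$u_V\le|G|+\sum_i|D_i|+\sum_Yu_Y$. Applying Lemma \ref{peierls} to the $D_i$, and the
inductive hypothesis to their interiors, we obtain
\begin{equation}\label{long}
\tilde Z_q(V)\le e^{f|V|+|\partial V|}
\sum_{\{D_i\}}e^{-a_q|G|/2}\prod_ie^{-(\tau-25)|D_i|}.
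\end{equation}
Let $\zeta(D)=e^{-\tau|D|/2}$ for long $D$ and $\zeta(D)=0$ otherwise, and write
$s=s(\zeta)$. Long sets have more than $1/a_q$ elements, so
$s\le e^{-1/a_q}\le a_q/2$. Decomposing $\Xi_\zeta(V)$ according to the outermost sets
and using \eqref{cluster} twice, we get
\[
e^{s|V|+|\partial V|}\ge\Xi_\zeta(V)\ge
\sum_{\{D_i\}}\prod_ie^{-(\tau/2+8)|D_i|+s|\Int D_i|}.
\]
After division by $e^{s|V|}$, this shows that the sum in \eqref{long} is at most
$e^{|\partial V|}$. This proves \eqref{upper}.

\emph{Step 2. The measures $\mu_q$.} Let $q$ be stable, so that
$K_q(D)\le e^{-\tau|D|/2}$ for all $D$. Under $\nu_{q,V}$, the supports of the
outermost contours have the same law as the outermost sets in $\Xi_{K_q}(V)$. In the
latter model a given family of sets is present with probability at most the product
of their weights. Hence a given block fails to be $q$-good with probability at most
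$e^{-\tau/4}=e^{-2n}$.

For the same reason, take two independent samples in volumes containing a box of
radius $2R$. Except with probability $O(e^{-R})$, the concentric box of radius $R$ is
surrounded by a circuit that is $q$-good in both samples. Inside the outermost such
circuit their conditional laws coincide. So $\nu_{q,V}$ converges to a measure $\nu_q$
as the distance from the origin to the complement of $V$ tends to infinity, uniformly
in $V$. The uniformity shows that $\nu_q$ is invariant under $L\bZ^2$, and conditioning
on a good circuit shows that it is mixing. We obtain $\mu_q$ from $\nu_q$ by placing
the marks independently and uniformly in their slots. This proves (2).

\emph{Step 3. There are no other states.} Let $\mu$ be an equilibrium state, and let
$\hat\mu$ be the law of $\hat x$. In this step constants may depend on $n$. Let
$\Lambda$ be an $M\times M$ square of blocks. Let $U$ consist of the two outer layers
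of $\Lambda$ and of all blocks of $\Lambda$ joined to them by paths of unsettled
blocks. We claim that
\begin{equation}\label{U}
\int e^{\epsilon|U|}\,d\hat\mu\le e^{O(M)}.
\end{equation}

Condition on the configuration outside $\Lambda$, so that the integral becomes a ratio
of two sums. Overwriting $\partial\Lambda$ with copies of one tile of class $(0,0)$
creates no new slots. It changes weights by a factor $e^{O(M)}$ and is at most
$e^{O(M)}$-to-one. So \eqref{lower}, applied with a stable type, shows that the
denominator is at least $e^{fM^2-O(M)}$. In the numerator we overwrite
$\partial\Lambda$ and place a fixed $x^q$ outside $\Lambda$. The two outer layers of
$\Lambda$ now belong to a single outermost contour, with support $D$ say, and
$|U|\le|D|+\sum_Yu_Y$. By Lemma \ref{peierls} and \eqref{upper}, the numerator is at
most
\[
e^{fM^2+O(M)}\sum_{D\supset\partial\Lambda}e^{-(\tau-17)|D|}\le e^{fM^2+O(M)}.
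\]
This proves \eqref{U}. By Jensen's inequality, the expectation of $|U|$ is $O(M)$.

Each component $V$ of $\Lambda\setminus U$ has connected complement, and $\partial V$
is $q$-good for one stable $q$. Given $U$ and these types, the configuration on $V$ has
law $\nu_{q,V}$. For fixed $R$, the expected number of blocks within distance $R$ of
$U$ is $o(M^2)$. Average a local function over its translates by the blocks of
$\Lambda$, and let $M\to\infty$ and then $R\to\infty$. By Step 2 and the invariance of
$\hat\mu$, we find that $\hat\mu$ is a convex combination of the $\nu_q$. Restoring the
marks gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n$ be large, let $\beta\in I_n$, and let $\mu$ be an equilibrium state. By Lemma
\ref{phases}, the ergodic components of $\mu$ under $L\bZ^2$ are among the $\mu_q$.
They are permuted by translations. By part (2) of that lemma, the translate of
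$\mu_{(k,v)}$ by $v'$ can only be $\mu_{(k,v+v')}$, and distinct types give distinct
measures. So the coefficient of $\mu_{(k,v)}$ in $\mu$ depends only on $k$.

It follows that every ergodic equilibrium state is the average $\mu_{k,\beta}$ of the
$A_k$ measures $\mu_{(k,v)}$, with $k=n$ or $k=n+1$. Such an average is periodic with
lattice $\Gamma_k$. Reduction preserves the energy, and $|\phi|\le2J$. Hence
\begin{equation}\label{energy}
\cE(\mu_{k,\beta})=\frac6{A_k}+O(Je^{-2n})=(3+o(1))\,4^{-k}.
\end{equation}

Let $I_n^-$ be the set of $\beta\in I_n$ at which there is an ergodic equilibrium state
with $k=n$, and define $I_n^+$ in the same way with $k=n+1$. These two sets cover
$I_n$. They are closed, because limits of equilibrium states are equilibrium states and
the two energies in \eqref{energy} are separated. Since the energy does not increase
with $\beta$, no point of $I_n^+$ lies strictly to the left of a point of $I_n^-$.

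At the left endpoint of $I_n$ we have $p_{n+1}\le\frac34p_n$, and at the right endpoint
we have $p_n=0$. By \eqref{scales} and Lemma \ref{phases}(1), the left endpoint is not
in $I_n^+$ and the right endpoint is not in $I_n^-$. Therefore $I_n^-$ and $I_n^+$ are
intervals meeting in exactly one point $\beta_n$, which is interior to $I_n$.

At $\beta_n$ we have $|p_n-p_{n+1}|\le L^{-2}$, that is,
\[
4(\log N_n-6\beta_n)-(\log N_{n+1}-6\beta_n)=O(4^{-n}).
\]
Since $\log N_k=(3k-5)\log2+o(1)$, this gives $\beta_n=\frac{n-2}2\log2+o(1)$. Finally,
the intervals $I_n$ cover a half-line, and
$[\beta_{n-1},\beta_n]=I_{n-1}^+\cup I_n^-$.
\end{proof}

\begin{remark}
The proof also describes the phases. Under $\mu_{n,\beta}$, the configuration on any
given square of side $4^n$ agrees with an element of $X_n$ with probability at least
$1-e^{-n}$. Thus the state is a periodic array of Robinson supertiles of order $n$ with
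rare local fluctuations. We have not addressed analyticity of the pressure between the
$\beta_n$, the range $\beta\le\beta_{n_0}$, or Gibbs measures that are not translation
invariant.
\end{remark}

Theorem \ref{main} contains part (ii) of the Main Theorem. We finish with parts (i)
and (iii).

\begin{corollary}\label{jump}
For $\beta>\beta_{n_0}$, the pressure is differentiable except at the points $\beta_n$.
At $\beta_n$ its derivative jumps by $(\frac94+o(1))4^{-n}$. The horizontal period of
any ergodic equilibrium state at $\beta$ lies between $(8-o(1))e^{2\beta}$ and
$(16+o(1))e^{2\beta}$.
\end{corollary}

\begin{proof}
Away from the $\beta_n$ the equilibrium state is unique. At $\beta_n$ the jump equals
$\cE(\mu_{n,\beta_n})-\cE(\mu_{n+1,\beta_n})$, which is given by \eqref{energy}. The
horizontal period of $\mu_{n,\beta}$ is $2^{n+1}$, and $e^{2\beta_n}\sim2^{n-2}$.
\end{proof}

\begin{corollary}\label{limit}
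As $\beta\to\infty$, the equilibrium states of $\beta\phi$ converge to the invariant
measure on Robinson tilings.
\end{corollary}

\begin{proof}
By \eqref{energy}, every accumulation point has energy $0$. Each mismatch has positive
cost, so such a measure is carried by the Robinson tilings, and these are uniquely
ergodic.
\end{proof}

\end{document}
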